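\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Ez}{\mathbb E}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sad}{\mathrm{sad}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Metric classification of endomorphisms of tori]
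{Rigidity and metric classification of ergodic endomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We classify the ergodic endomorphisms of tori up to isomorphism of
measure preserving transformations. Automorphisms are known to be
classified by their entropy, and expanding endomorphisms by their
degree. We show that the remaining case is rigid: if no irreducible
factor of the characteristic polynomial of $\beta$ is unimodular or
expanding, then every measurable map intertwining an exact toral
endomorphism with $\beta$ is affine. In general, the entropy, the degree
and the integral conjugacy class of a canonical subquotient form a
complete system of invariants. We also classify the rational
polymorphisms of compact abelian groups considered in \cite{CV}.
\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a torus with its Haar measure and let $\alpha$ be an ergodic
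endomorphism of $H$. Composition with $\alpha$ is an isometry $s_\alpha$
of $L^2H$. Cuntz and Vershik \cite{CV} showed that, for exact $\alpha$,
the C*-algebra generated by $s_\alpha$ and $C(H)$ is determined by its
$K$-theory, which they computed. They also discussed the orbit partition
of $\alpha$, which is always hyperfinite. Both objects thus retain little
of $\alpha$. One may ask how much is retained by the operator $s_\alpha$
itself, together with the multiplication algebra $L^\infty H$. This is the
problem of deciding when two endomorphisms are \emph{metrically
isomorphic}, that is, conjugate by an isomorphism of measure spaces.

For automorphisms the answer has been known since the work of Ornstein
\cite{Or} and Katznelson \cite{Ka}: entropy is the only invariant. The
metric theory of non-invertible group endomorphisms goes back to Rokhlin
\cite{Ro1,Ro2}. Here Ornstein's theorem classifies only the natural
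extension. An isomorphism of the endomorphisms themselves must in addition
respect the decreasing sequence of $\sigma$-algebras $\alpha^{-n}\cB$,
cf.\ \cite{Ve,PW}.

In this paper we solve the problem for all ergodic endomorphisms of tori.
An irreducible factor of the characteristic polynomial of $\alpha$ is of
one of three kinds. It may be unimodular (constant term $\pm1$), it may be
expanding (all roots outside the unit circle), or it may be neither, in
which case we say that it is of \emph{saddle type}. The factors of the
third kind determine a subquotient $\alpha_\sad$ of $\alpha$, defined in
section \ref{parts}. We prove in Theorem \ref{class} that $\alpha$ and
$\beta$ are metrically isomorphic if and only if
\begin{equation}\label{main}
h(\alpha)=h(\beta),\qquad \deg\alpha=\deg\beta,\qquad
\alpha_\sad\cong\beta_\sad .
\end{equation}
Here $h$ is the entropy, and the last condition means that the two
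integral matrices have the same size $N$ and are conjugate under
$GL_N(\Zz)$.

The main point is the necessity of the third condition. It comes from a
rigidity theorem (Theorem \ref{rigid}), according to which every
measurable map intertwining an exact endomorphism with an endomorphism of
saddle type is affine. No regularity is assumed, and the map need not be
invertible or preserve the measure. For instance, the only measurable
self-maps of $\Tz^2$ that commute with
$\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$ are the
integral polynomials in this matrix, although its natural extension is a
Bernoulli shift. We also obtain two non-isomorphic endomorphisms of
$\Tz^2$ which are factors of each other and have the same natural
extension and the same C*-algebra.

Several parts of the picture were known. Krzy\.zewski \cite{Kr}
characterized the exact toral endomorphisms and split a general one,
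metrically, into an automorphism and an exact endomorphism. Using the
isomorphism theorem of Hoffman and Rudolph \cite{HR}, Mihailescu
\cite{Mi1} proved that expanding toral endomorphisms are one-sided
Bernoulli shifts, and in \cite{Mi2} that the other hyperbolic ones are
not. A recent account of these results is given by Leuridan \cite{Le}.
Mihailescu and Munteanu \cite{MM} distinguish toral endomorphisms by their
inverse entropy, which equals $h(\alpha)-\log\deg\alpha$. As far as we
know, no two exact toral endomorphisms with the same entropy and degree
had been shown to be non-isomorphic. Theorems asserting that measurable
isomorphisms are affine are familiar for actions of $\Zz^d$ with $d\geq2$
\cite{KS,KKS}, while here there is only one transformation. In the
topological category, rigidity caused by non-invertibility was found by
An, Gan, Gu and Shi \cite{AGGS}, who showed that certain continuous
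conjugacies are smooth along stable leaves.

The proof has two steps. In section \ref{stable} we study the conditional
distribution of an equivariant map along the contracting directions. After
magnification it converges to a measure which depends only on the tail
$\sigma$-algebra, and this forces the limit to be Lebesgue measure on a
subspace. In section \ref{subtorus} we use Liouville's inequality to
replace this subspace by a rational one. The resulting entropy inequality
(Theorem \ref{core}) was suggested by the theorem of Hochman \cite{Ho} on
self-similar measures and by its extension to ergodic measures due to
Jordan and Rapaport \cite{JR}. We use neither these results nor an inverse
theorem for entropy. Some of the tools have a history of their own.
Translation invariance of conditional measures is deduced from their
constancy as in Katok and Spatzier \cite{KSp}, and the information
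quantities of section \ref{stable} are relatives of the projection entropy
of Feng and Hu \cite{FH}. Gaussian smoothing of entropy appears in
\cite{BV}, the separation estimate is in the spirit of Garsia \cite{Ga},
and the passage to approximating rational subspaces follows an idea of
Rapaport \cite{Ra}.

Finally we consider the second class of transformations treated in
\cite{CV}. These are the rational polymorphisms, a special case of the
algebraic polymorphisms of Schmidt and Vershik \cite{SV}. In section
\ref{poly} we show that they are all rigid, on arbitrary compact abelian
groups. This case is much easier, because two independent endomorphisms
are available.

\section{The three parts of an endomorphism of a torus}\label{parts}

All groups are written additively. Let $H=U/\Lambda$ be a torus, where $U$
is a real vector space and $\Lambda$ a lattice. Endomorphisms of $H$ are
always assumed to be surjective. Such an endomorphism $\alpha$ is given by
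an invertible linear map $A$ of $U$ with $A\Lambda\subset\Lambda$, and its
degree is $\deg\alpha=|\Ker\alpha|=|\det A|$. It is ergodic if and only if
no eigenvalue of $A$ is a root of unity. It is \emph{exact}, meaning that
$\bigcap_n\alpha^{-n}\cB$ is trivial, if and only if the subgroup
$$L_\alpha=\bigcup_{n}\Ker\alpha^n$$
is dense, see \cite[section 2]{CV}. The invariant subtori of $H$
correspond to the $A$-invariant subspaces of $U$ which are rational,
i.e.\ spanned by vectors of $\Lambda$.

If $V$ is an $A$-invariant subspace of $U$, or a quotient of two such
subspaces, we put
$$\sigma(V)=\sum_{|\lambda|<1}\log\frac1{|\lambda|},$$
the sum being taken over the eigenvalues of $A$ on $V$ with their
multiplicities. This number is additive in exact sequences. We use the
same notation for invariant subtori and their quotients. The classical
formula $h(\alpha)=\sum_{|\lambda|>1}\log|\lambda|$ shows that
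\begin{equation}\label{sigma}
\sigma(H)=h(\alpha)-\log\deg\alpha .
\end{equation}

\begin{definition}
Let $p$ be a monic irreducible integral polynomial with $p(0)\neq0$. We
call $p$ \emph{unimodular} if $p(0)=\pm1$, \emph{expanding} if all its
roots have modulus greater than $1$, and of \emph{saddle type} otherwise.
An endomorphism is expanding, or of saddle type, if all irreducible
factors of its characteristic polynomial are.
\end{definition}

An algebraic integer $\lambda$ of modulus $1$ is a unit, since
$\lambda^{-1}=\bar\lambda$. A polynomial of saddle type therefore has no
root on the unit circle and at least one root inside it. Being of saddle
type passes to invariant subtori, to quotients and to products. In
particular,
\begin{equation}\label{pos}
\sigma(K)>0\quad\text{if $\alpha$ is of saddle type and $K\neq0$ is an
invariant subtorus.}
\end{equation}

For general $\alpha$, consider the primary decomposition of $A$ over the
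rationals. Let $H_1$ be the subtorus belonging to the factors which are
not unimodular, and $H_e\subset H_1$ the subtorus belonging to the
expanding factors.

\begin{definition}
The \emph{saddle part} of $\alpha$ is the endomorphism $\alpha_\sad$
induced on $H_\sad=H_1/H_e$.
\end{definition}

Part (a) of the next lemma and the first splitting in (b) are due to
Krzy\.zewski \cite{Kr}. The series in the proof is the one used in
\cite{Le}.

\begin{lemma}\label{split}
\begin{itemize}
\item[(a)] $\alpha$ induces an automorphism of $H/H_1$ and an exact
endomorphism of $H_1$. Thus $\alpha$ is exact if and only if $H=H_1$.
\item[(b)] There are metric isomorphisms $H\cong H/H_1\times H_1$ and
$H_1\cong H_\sad\times H_e$ which carry $\alpha$ to the product of the
induced endomorphisms.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On $H/H_1$ the determinant is $\pm1$. Let $\vp$ be the dual
endomorphism of $\hat H_1$. It restricts to an automorphism of the free
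abelian group $\bigcap_n\vp^n\hat H_1$. This group is zero, because the
characteristic polynomial of $\vp$ has no unimodular factor. By duality,
$\alpha$ is exact on $H_1$.

(b) Let $K$ be an invariant subtorus on whose tangent space $W$ there is
no eigenvalue of modulus $1$. Assume that $\alpha$ is invertible on $H/K$
or expanding on $K$. Choose a Borel section $j:H/K\to H$ and a bounded
Borel map $b:H/K\to W$ such that $\alpha j(y)-j(\alpha y)=b(y)$ modulo
$\Lambda$. Let $b^+$ and $b^-$ be the expanding and contracting components
of $b$, and put
$$u(y)=-\sum_{k\geq0}A^{-k-1}b^+(\alpha^ky)
+\sum_{k\geq1}A^{k-1}b^-(\alpha^{-k}y).$$
The second sum is absent in the expanding case. Then
$u(\alpha y)-Au(y)=b(y)$, so that the section $j+u$ commutes with
$\alpha$. The map $(y,k)\mapsto j(y)+u(y)+k$ is a metric isomorphism from
$H/K\times K$ to $H$. We apply this to $H_1\subset H$ and to
$H_e\subset H_1$.
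\end{proof}

\section{The stable coordinate of an equivariant map}\label{stable}

In this section and the next, $T$ is a mixing measure preserving
transformation of a Lebesgue probability space $(X,\cB,\mu)$. Maps and
$\sigma$-algebras are considered modulo null sets. We put
$$\cB_n=T^{-n}\cB,\qquad \cT=\bigcap_n\cB_n .$$
Since $T^{-1}\cT=\cT$, entropies conditioned on $\cT$ do not change when
all variables are composed with $T$. We write $\sH$ for Shannon entropy,
$\fh$ for differential entropy and $\sI$ for mutual information. Thus
$\sI(P;\mathcal C\mid\mathcal D)=\sH(P\mid\mathcal D)-
\sH(P\mid\mathcal C\vee\mathcal D)$ for a finite partition $P$.

Let $\alpha$ be an endomorphism of $H=U/\Lambda$ and let $f:X\to H$ be a
measurable map which is \emph{equivariant}, i.e.\ $f\circ T=\alpha\circ f$.
Choose any bounded measurable lift $F:X\to U$ of $f$ and put
$$F_n=F\circ T^n,\qquad d_n=F_{n+1}-AF_n,\qquad
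D_n=F_n-A^nF_0=\sum_{k=0}^{n-1}A^{n-1-k}d_k .$$
The ``digits'' $d_n=d_0\circ T^n$ take their values in a finite subset of
$\Lambda$. Let $\cF_n$ be the $\sigma$-algebra generated by $\cT$ and the
$d_k$, $k\geq n$. Then $\cF_n=T^{-n}\cF_0\subset\cB_n$.

Let $E\subset U$ be the stable subspace of $A$, belonging to the
eigenvalues of modulus less than $1$, and let $\pi:U\to E$ be the spectral
projection. We may assume that $E\neq0$, and we fix a Euclidean norm on
$U$ for which $r=\|A|_E\|<1$. The \emph{stable coordinate} $z_n=\pi F_n$
satisfies
\begin{equation}\label{z}
z_{n+1}=Az_n+\pi d_n,\qquad z_n=A^nz_0+\pi D_n .
\end{equation}
We are going to determine how much of $z_0$ is left undetermined by
$\cF_0$. The following standard fact is the only place where mixing is
used.

\begin{lemma}\label{const}
A measurable family of subspaces $V(x)\subset E$ with $V(Tx)=AV(x)$ is
constant.
\end{lemma}

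\begin{proof}
The dimension of $V(x)$ is constant. Passing to an exterior power, we may
assume that $V(x)$ is a line and that $V(Tx)=BV(x)$ for an invertible
linear map $B$. We restrict $B$ to the span of the essential range of $V$.
Choose $n_j\to\infty$ such that $B^{n_j}/\|B^{n_j}\|$ converges to some
$B_\infty\neq0$. The set $X_0$ on which $B_\infty V(x)\neq0$ has positive
measure, and $V(T^{n_j}x)$ converges for $x\in X_0$. Let $\phi$ be a real
continuous function on projective space. By mixing, the limit of
$\phi(V(T^{n_j}x))$ on $X_0$ must be the constant $\int\phi(V)\,d\mu$.
Applying this also to $\phi^2$, we see that $\phi(V)$ has variance zero.
\end{proof}

We now observe $z_n$ through a Gaussian noise of size $A^n$. Enlarge the
probability space by two centred Gaussian vectors $\xi'$ and $\eta$ in
$E$, independent of each other and of $x$, with covariances $1$ and
$1-AA^*$ (here $A$ stands for $A|_E$). Then
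$$\xi=A\xi'+\eta$$
is again a standard Gaussian vector. We denote its density by $p$. Let
$\cG_n$ be the $\sigma$-algebra generated by $\cF_n$ and $z_n+A^n\xi$. By
\eqref{z},
$$z_{n+1}+A^{n+1}\xi=A(z_n+A^n\xi)+\pi d_n .$$
Hence the $\cG_n$ decrease. Their intersection $\cG_\infty$ contains
$\cT$.

\begin{lemma}\label{limit}
There is an $A$-invariant subspace $V\subset E$ such that the conditional
distribution of $\xi$ given $\cG_\infty$ equals the conditional
distribution of $\xi$ given $\xi\bmod V$.
\end{lemma}

\begin{proof}
Let $\theta$ be a non-zero Radon measure on $E$ and $g\in E$. If the
measure $p(g-v)\,d\theta(v)$ is finite, we normalize it and denote its
image under $v\mapsto g-v$ by $\theta^g$. Since $p>0$, the pair
$(\theta^g,g)$ determines $\theta$ up to a positive factor.

Let $\mu_n(x)=\mu_0(T^nx)$ be the conditional distribution of $z_n$ given
$\cF_n$, and let $\theta_n(x)$ be its image under the map
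$z\mapsto A^{-n}(z-z_n(x))$. Then $\theta_n$ is $\cB_n$-measurable and
\begin{equation}\label{equi}
\theta_n(Tx)=A_*\theta_{n+1}(x).
\end{equation}
By Bayes' formula, the conditional distribution of $z_n$ given $\cG_n$ is
proportional to
\begin{equation}\label{bayes}
p\big(\xi-A^{-n}(z-z_n)\big)\,d\mu_n(z).
\end{equation}
Therefore the conditional distribution of $\xi$ given $\cG_n$ is
$\theta_n(x)^\xi$. By the reverse martingale theorem it converges weakly,
almost surely, to the conditional distribution $\Pi=\Pi(x,\xi)$ of $\xi$
given $\cG_\infty$.

As $p$ is continuous and positive, it follows that for almost every
$(x,g)$ the measures
$$\Big(\int p(g-v)\,d\theta_n(x)(v)\Big)^{-1}\theta_n(x)$$
converge vaguely to a non-zero Radon measure $\theta_{x,g}$ with
$(\theta_{x,g})^g=\Pi(x,g)$. For fixed $x$, the limits belonging to
different $g$ are proportional. By Fubini's theorem we can fix $g_0$ such
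that $\theta(x)=\theta_{x,g_0}$ exists for almost every $x$. Then $\theta$
is $\cB_n$-measurable for every $n$, hence $\cT$-measurable, and
\begin{equation}\label{Pi}
\Pi=\theta^\xi\quad\text{almost surely.}
\end{equation}
By \eqref{equi}, $\theta(Tx)$ is proportional to $A_*\theta(x)$.

The point is now that both $\Pi$ and $\theta$ are
$\cG_\infty$-measurable. Conditioning \eqref{Pi} on $\cG_\infty$, we find
that almost surely $\Pi=\theta^{g}$ for $\Pi$-almost every $g$. In other
words, $\theta^\xi=\theta^{\xi-v}$ for $\theta$-almost every $v$. This
equation says that the translate of $\theta$ by $v$ is proportional to
$\theta$. The vectors with this property form a closed subgroup
$\Gamma(x)$ of $E$, on which the factor of proportionality is a continuous
positive character. We have just seen that $\theta(x)$ is carried by
$\Gamma(x)$. So it is the product of a Haar measure of $\Gamma(x)$ with a
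positive character. In particular $\Gamma(x)$ is the support of
$\theta(x)$, and $\Gamma(Tx)=A\Gamma(x)$.

By Lemma \ref{const}, the linear span of $\Gamma(x)$ is a fixed invariant
subspace $V$. The function $R(x)=\sup_{v\in V}\dist(v,\Gamma(x))$ is
finite and satisfies $R(Tx)\leq rR(x)$. Since $T$ preserves $\mu$, it
vanishes, so that $\Gamma(x)=V$. Thus $\theta(x)$ has a density on $V$
proportional to $e^{\ell_x}$, where $\ell_x$ is a linear form. From
$\ell_x=\ell_{Tx}\circ A$ we get $\|\ell_x\|\leq r\|\ell_{Tx}\|$, whence
$\ell_x=0$ for the same reason. Therefore $\theta(x)$ is a Lebesgue
measure on $V$, and \eqref{Pi} is the assertion.
\end{proof}

\begin{proposition}\label{V}
The subspace $V$ of Lemma \ref{limit} has the following properties.
\begin{itemize}
\item[(a)] $z_0\bmod V$ is $\cF_0$-measurable.
\item[(b)] $\liminf_n\frac1n\,\sI(D_n;\cB_n\mid\cT)\geq\sigma(V)$.
\end{itemize}
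\end{proposition}

\begin{proof}
(a) By Lemma \ref{limit}, $\xi\bmod V$ is $\cG_\infty$-measurable. Hence
$z_0=(z_0+\xi)-\xi$ is $\cG_0$-measurable modulo $V$. The conditional
distribution of $z_0$ given $\cG_0$ is thus carried by a single coset of
$V$. By \eqref{bayes} it is equivalent to $\mu_0$, so the same is true of
$\mu_0$.

(b) Put $b_n=\fh(z_0+A^n\xi\mid\cF_0)$. This is finite because $z_0$ is
bounded. By stationarity and by the independence of $x$, $\xi'$ and
$\eta$,
\begin{align*}
\sI(\eta;\cG_n)&=\sI(\eta;z_n+A^n\xi\mid\cF_n)\\
&=\fh(z_n+A^n\xi\mid\cF_n)-\fh(z_n+A^{n+1}\xi'\mid\cF_n)=b_n-b_{n+1}.
\end{align*}
These numbers decrease to $\sI(\eta;\cG_\infty)$. Indeed, let $k(w)$ be
the density of $\eta$ and $k(w\mid\xi)$ its conditional density given
$\xi$, which is bounded. For $n\leq\infty$ the conditional density of
$\eta$ given $\cG_n$ is $k_n(w)=\Ez(k(w\mid\xi)\mid\cG_n)$, and
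$$\sI(\eta;\cG_n)=\int\Ez\,\phi\Big(\frac{k_n(w)}{k(w)}\Big)k(w)\,dw,
\qquad\phi(t)=t\log t-t+1\geq0 .$$
For each $w$ the integrand decreases to its value at $n=\infty$, by
Jensen's inequality and the reverse martingale theorem, and the integral
is finite for $n=0$.

By Lemma \ref{limit} we have $k_\infty(w)=\Ez(k(w\mid\xi)\mid\xi\bmod V)$.
Consequently
$$\sI(\eta;\cG_\infty)=\sI(\eta;\xi\bmod V)
=\fh(\xi\bmod V)-\fh(A\xi'\bmod V)=\sigma(E/V),$$
and so $b_n=-n\sigma(E/V)+o(n)$. On the other hand, \eqref{z} gives
$$\fh(z_n+A^n\xi\mid D_n,\cF_n)=\fh(A^n(z_0+\xi)\mid D_n,\cF_n)
\leq\fh(z_0+\xi)-n\sigma(E).$$
Subtracting this from $b_n=\fh(z_n+A^n\xi\mid\cF_n)$, we obtain
$$\sH(D_n\mid\cF_n)-\sH(D_n\mid\cG_n)
=\sI(D_n;z_n+A^n\xi\mid\cF_n)\geq n\sigma(V)-o(n).$$
Finally $\sH(D_n\mid\cF_n)\leq\sH(D_n\mid\cT)$, while
$\sH(D_n\mid\cG_n)\geq\sH(D_n\mid\cB_n,\xi)=\sH(D_n\mid\cB_n)$.
\end{proof}

\section{The subtorus associated with an equivariant map}\label{subtorus}

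We keep the notation of section \ref{stable}. The lattice has played
almost no role so far, and we have no arithmetic information about $V$. We
shall replace $V$ by rational subspaces, spanned by lattice vectors whose
stable components lie very close to $V$.

\begin{lemma}\label{liou}
For $C>0$ and $R>1$, let $W(R)$ be the smallest $A$-invariant subspace of
$U$ containing all $w\in\Lambda$ with
$$|w|\leq R,\qquad\dist(\pi w,V)\leq R^{-C}.$$
Then $W(R)$ is rational, and $C$ can be chosen so that
$\sigma(W(R))\leq\sigma(V)$ for all sufficiently large $R$.
\end{lemma}

\begin{proof}
Identify $\Lambda$ with $\Zz^N$. The space $W(R)$ is spanned by the
lattice vectors $A^jw$, where $0\leq j<N$ and $w$ is as above. Let $t$ be
the degree of the splitting field of the characteristic polynomial of $A$,
and take $C=Nt$.

Let $\lambda$ be an eigenvalue with $|\lambda|<1$ and let $P_\lambda$ be
its spectral projection in $\Cz^N$. The entries of $P_\lambda$ lie in the
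splitting field, and $P_\lambda=P_\lambda\pi$. The multiplicity of
$\lambda$ on $V$ is $m=\dim P_\lambda V_\Cz$, and its multiplicity on
$W(R)$ is the rank of the family of vectors $P_\lambda A^jw$. It suffices
to show that this rank is at most $m$. We may assume that $m<N$.

Each $P_\lambda A^jw$ has norm $O(R)$ and lies at distance $O(R^{-C})$
from $P_\lambda V_\Cz$. Hence every minor $\Delta$ of order $m+1$ formed
from these vectors is $O(R^{N-1-C})$. After multiplication by a fixed
positive integer, $\Delta$ becomes an algebraic integer of the splitting
field, all of whose conjugates are $O(R^N)$. If $\Delta\neq0$, the product
of these conjugates has modulus at least $1$. Then $|\Delta|$ is bounded
below by a positive constant times $R^{-N(t-1)}=R^{N-C}$. For large $R$
this is impossible, and all such minors vanish.
\end{proof}

\begin{lemma}\label{Wn}
There are invariant rational subspaces $W_n$ of $U$ such that
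$\sigma(W_n)\leq\sigma(V)$ for large $n$ and
$\sH(D_n\bmod W_n\mid\cT)=o(n)$.
\end{lemma}

\begin{proof}
By the chain rule, stationarity and the martingale theorem,
\begin{align*}
\sI(d_0,\dots,d_{n-1};\cF_n\mid\cT)
&=\sum_{k=0}^{n-1}\big(\sH(d_0\mid d_1,\dots,d_k,\cT)
-\sH(d_0\mid\cF_1)\big)\\
&=o(n).
\end{align*}
Partition $E/V$ by a grid of cubes of diameter $r^n$ (trivially, if
$V=E$), and let $[z]_n$ denote the cube containing $z\bmod V$. By
Proposition \ref{V} (a), $[z_n]_n$ is $\cF_n$-measurable. By \eqref{z},
$z_n=\pi D_n+O(r^n)$, so that $[z_n]_n$ has a bounded number of possible
values once $d_0,\dots,d_{n-1}$ are given. Therefore
\begin{equation}\label{small}
\begin{split}
\sH([z_0]_n\mid\cT)=\sH([z_n]_n\mid\cT)&=\sI([z_n]_n;\cF_n\mid\cT)\\
&\leq\sI(d_0,\dots,d_{n-1};\cF_n\mid\cT)+O(1)=o(n).
\end{split}
\end{equation}

Take $C$ as in Lemma \ref{liou}. Choose $R>1$ with $2|D_n|\leq R^n$ for
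all $n\geq1$, and an integer $\kappa$ with $2r^\kappa\leq R^{-C}$. Put
$W_n=W(R^n)$. Suppose that the pair $([z_0]_{\kappa n},[z_n]_{\kappa n})$
takes the same value at $x$ and $x'$. By \eqref{z}, the lattice vector
$w=D_n(x)-D_n(x')$ then satisfies
$$|w|\leq R^n,\qquad\dist(\pi w,V)\leq2r^{\kappa n}\leq R^{-Cn},$$
and so it lies in $W_n$. Thus $D_n\bmod W_n$ is a function of this pair.
Its entropy given $\cT$ is at most $2\sH([z_0]_{\kappa n}\mid\cT)$, which
is $o(n)$ by \eqref{small}.
\end{proof}

The identity $D_{n+m}=D_m\circ T^n+A^mD_n$ shows that the sequence
$\sH(D_n\mid\cT)$ is subadditive. We put
$$\gamma(F)=\lim_n\frac1n\sH(D_n\mid\cT)=\inf_n\frac1n\sH(D_n\mid\cT).$$
For an endomorphism of saddle type, this number cannot be small without
being zero.

\begin{lemma}\label{gap}
Let $\alpha$ be of saddle type, $H\neq0$, and let $\ve(\alpha)$ be the
smallest of the numbers $\log(1/|\lambda|)$, where $\lambda$ is an
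eigenvalue with $|\lambda|<1$. If $\gamma(F)<\ve(\alpha)$, then $f$ is
$\cT$-measurable.
\end{lemma}

\begin{proof}
By Proposition \ref{V} (b) we have $\sigma(V)\leq\gamma(F)<\ve(\alpha)$,
so that $V=0$. By \eqref{pos}, the subspaces $W_n$ of Lemma \ref{Wn} are
then zero for large $n$. Hence $\sH(D_n\mid\cT)=o(n)$.

Put $f_n=f\circ T^n$. Let $Q$ be a finite Borel partition of $H$ into sets
on which $\alpha$ is injective, and let $q_k$ be the element of $Q$
containing $f_k$. Then $f_k$ and the pair $(q_k,f_{k+1})$ determine each
other, and the chain rule gives
$$\sH(q_0,\dots,q_{n-1}\mid f_n,\cT)=n\,\sH(q_0\mid f_1,\cT).$$
Given $f_n$, the lift $F_n$ has a bounded number of possible values, and
$F_0=A^{-n}(F_n-D_n)$. The left hand side is therefore at most
$\sH(D_n\mid\cT)+O(1)=o(n)$. It follows that $\sH(q_0\mid f_1,\cT)=0$,
i.e.\ that $f_0$ is measurable with respect to $f_1$ and $\cT$. By
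iteration it is measurable with respect to $f_n$ and $\cT$, and thus with
respect to $\cB_n$, for every $n$.
\end{proof}

\begin{definition}
For a finite partition $P$ of $X$ let
$P^n=P\vee T^{-1}P\vee\dots\vee T^{-(n-1)}P$. The \emph{defect} of $T$ is
$$\delta(T)=\sup_P\ \limsup_n\frac1n\,\sI(P^n;\cB_n\mid\cT).$$
\end{definition}

The defect is a version, relative to $\cT$, of the inverse entropy of
\cite{MM}.

\begin{theorem}\label{core}
Let $T$ be mixing, let $\alpha$ be an endomorphism of saddle type of a
torus $H$, and let $f:X\to H$ be equivariant. Then there is an invariant
subtorus $K$ of $H$ such that $f\bmod K$ is $\cT$-measurable and
$\sigma(K)\leq\delta(T)$.
\end{theorem}

\begin{proof}
We may assume that $H\neq0$. If $P$ is the partition defined by $d_0$,
then $D_n$ is $P^n$-measurable. Proposition \ref{V} (b) therefore shows
that $\sigma(V)\leq\delta(T)$. By Lemma \ref{Wn} we can fix $n$ such that
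$$\sigma(W_n)\leq\delta(T),\qquad
\frac1n\sH(D_n\bmod W_n\mid\cT)<\ve(\alpha).$$
Let $K$ be the subtorus with tangent space $W_n$. If $K=H$ we are done.
Otherwise $\alpha$ induces on $H/K$ an endomorphism $\bar\alpha$ of saddle
type with $\ve(\bar\alpha)\geq\ve(\alpha)$. The map $\bar F=F\bmod W_n$ is
a bounded lift of $f\bmod K$, and the sums of its digits are the
$D_k\bmod W_n$, $k\geq1$. Since $\gamma(\bar F)$ is an infimum over $k$,
we have $\gamma(\bar F)<\ve(\bar\alpha)$. Now apply Lemma \ref{gap} to
$\bar F$.
\end{proof}

\section{Rigidity and classification}\label{classif}

In view of Lemma \ref{split}, we have to consider products of an
automorphism with an exact endomorphism.

\begin{lemma}\label{defect}
Let $S$ be a mixing automorphism of a Lebesgue probability space $Y$,
which may be a single point, and let $\alpha$ be an exact endomorphism of
a torus $H$. Then $T=S\times\alpha$ is mixing, $\cT$ is the
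$\sigma$-algebra of $Y$, and $\delta(T)\leq\sigma(H)$.
\end{lemma}

\begin{proof}
Exact transformations are mixing, and so are products of mixing
transformations. A $\cT$-measurable function is invariant under
translation of the second variable by the dense subgroup $L_\alpha$, and
hence depends only on $y\in Y$. The converse holds since $S$ is
invertible.

For every finite partition $P$ we have
$\lim\frac1n\sH(P^n\mid\cT)\leq h(\alpha)$. This is clear for product
partitions and follows in general by approximation. In the definition of
$\delta(T)$ we may assume that $P$ refines a partition of $H$ into sets on
which $\alpha$ is injective. Given $\cB_n$, the second coordinate is
uniformly distributed on a coset of $\Ker\alpha^n$, whose points are then
separated by $P^n$. Thus $\sH(P^n\mid\cB_n)=n\log\deg\alpha$, and the
assertion follows from \eqref{sigma}.
\end{proof}

\begin{lemma}\label{fourier}
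Let $H,H'$ be compact abelian groups with countable duals, $L$ a dense
subgroup of $H$ and $f:Y\times H\to H'$ a measurable map. Suppose that
for each $l\in L$ the function
$$\Delta_l(y,x)=f(y,x+l)-f(y,x)$$
is constant almost everywhere. Then $f(y,x)=\psi(y)+Mx$ almost everywhere,
where $M:H\to H'$ is a continuous homomorphism and $\psi$ is measurable.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $H'$ and expand $\chi\circ f$ in a Fourier
series in $x$. Any character of $H$ whose coefficient is not zero must
take the value $\chi(\Delta_l)$ at each $l\in L$. So there is exactly one
such character. It depends multiplicatively on $\chi$, and is therefore of
the form $\chi\circ M$ for a continuous homomorphism $M$. For every $\chi$
the function $\chi(f(y,x)-Mx)$ depends only on $y$.
\end{proof}

\begin{theorem}\label{rigid}
Let $S$ and $\alpha$ be as in Lemma \ref{defect}, and let $\beta$ be an
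endomorphism of saddle type of a torus $H'$. Let $f:Y\times H\to H'$ be a
measurable map such that $f(Sy,\alpha x)=\beta f(y,x)$ almost everywhere.
Then
$$f(y,x)=\psi(y)+Mx$$
almost everywhere, where $M:H\to H'$ is a continuous homomorphism with
$M\alpha=\beta M$, and $\psi\circ S=\beta\circ\psi$.
\end{theorem}

\begin{proof}
Let $\rho:H\to H_\sad=H/H_e$ be the quotient map. We apply Theorem
\ref{core} to $T=S\times\alpha$ and to the equivariant map
$$Y\times H\longrightarrow H_\sad\times H',\qquad
(y,x)\longmapsto(\rho x,f(y,x)).$$
Together with Lemma \ref{defect}, it gives an invariant subtorus $K$ of
$H_\sad\times H'$ such that $(\rho x,f(y,x))\bmod K$ depends only on $y$
and
$$\sigma(K)\leq\sigma(H)=\sigma(H_\sad).$$

Let $K_1$ be the image of $K$ in $H_\sad$. Then $\rho x\bmod K_1$ depends
only on $y$, which forces $K_1=H_\sad$. Let
$K_0=\{x'\in H':(0,x')\in K\}$. On the identity component of $K_0$ the
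value of $\sigma$ is $\sigma(K)-\sigma(H_\sad)\leq0$. By \eqref{pos},
$K_0$ is finite. We can thus choose $j$ such that $\beta^j$ annihilates
$K_0\cap L_\beta$.

Let $l\in L_\alpha$ and define $\Delta_l$ as in Lemma \ref{fourier}. If
$\alpha^nl=0$, equivariance gives $\beta^n\Delta_l=0$. Moreover
$(\rho l,\Delta_l)\in K$ almost everywhere. Any two essential values of
$\Delta_l$ therefore differ by an element of $K_0\cap L_\beta$. It follows
that
$$\Delta_{\alpha^jl}\circ T^j=\beta^j\Delta_l$$
is constant, and hence so is $\Delta_{\alpha^jl}$. Since
$\alpha^jL_\alpha=L_\alpha$, Lemma \ref{fourier} applies and gives
$f(y,x)=\psi(y)+Mx$. Equivariance now reads
$(M\alpha-\beta M)x=\beta\psi(y)-\psi(Sy)$. Both sides must be constant,
and the constant is zero since the left hand side is a homomorphism.
\end{proof}

\begin{corollary}\label{affine}
Let $\alpha$ be exact and $\beta$ of saddle type. The measurable maps
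$f:H\to H'$ with $f\circ\alpha=\beta\circ f$ are, up to null sets, exactly
the maps $x\mapsto Mx+a$, where $M$ is a continuous homomorphism,
$M\alpha=\beta M$ and $\beta a=a$. In particular, every metric isomorphism
and every factor map between endomorphisms of saddle type is affine.
\end{corollary}

\begin{proof}
Take for $Y$ a single point.
\end{proof}

For the two other parts of an endomorphism we quote known results. An
ergodic automorphism of a torus is isomorphic to a two-sided Bernoulli
shift \cite{Ka}, and such shifts are isomorphic if they have the same
entropy \cite{Or}. An expanding endomorphism of degree $d$ is isomorphic
to the one-sided Bernoulli shift on $d$ equally likely symbols
\cite[Theorem 1]{Mi1}; on the circle this is the usual expansion in digits.

\begin{theorem}\label{class}
Let $\alpha$ and $\beta$ be ergodic endomorphisms of the tori $H$ and
$H'$, of arbitrary dimensions. Then $\alpha$ and $\beta$ are metrically
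isomorphic if and only if $h(\alpha)=h(\beta)$, $\deg\alpha=\deg\beta$,
and there is an isomorphism of compact groups $H_\sad\to H'_\sad$ which
conjugates $\alpha_\sad$ to $\beta_\sad$.
\end{theorem}

\begin{proof}
Suppose that the three conditions hold. By Lemma \ref{split}, $\alpha$ is
isomorphic to the product of $\alpha_\sad$, an expanding endomorphism and
an ergodic automorphism, any of which may be trivial. The expanding factor
has degree $d=\deg\alpha/\deg\alpha_\sad$, and the automorphism has
entropy $h(\alpha)-h(\alpha_\sad)-\log d$. These two numbers are the same
for $\beta$. By the results just quoted, each of the three factors of
$\alpha$ is isomorphic to the corresponding factor of $\beta$.

Conversely, suppose that $\alpha$ and $\beta$ are metrically isomorphic.
Entropy and degree are metric invariants. Put $Y=H/H_1$ and $Y'=H'/H_1'$.
The induced automorphisms of $Y$ and $Y'$ are Bernoulli, hence mixing. By
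Lemma \ref{split} there is an isomorphism
$\Phi:Y\times H_1\to Y'\times H_1'$ of the product systems. It preserves
the tail $\sigma$-algebras, so by Lemma \ref{defect} it has the form
$\Phi(y,x)=(\tau y,\Phi_yx)$ for an isomorphism $\tau:Y\to Y'$.

Let $\rho:H_1\to H_\sad$ and $\rho':H_1'\to H_\sad'$ be the quotient maps.
By Theorem \ref{rigid}, $\rho'\Phi_yx$ is the sum of a function of $y$ and
an equivariant homomorphism in $x$. The image of $H_e$ under this
homomorphism is an invariant subtorus of $H'_\sad$ on which $\beta_\sad$
is expanding, and is zero by \eqref{pos}. Thus
$$\rho'\Phi_yx=\psi(y)+M\rho x$$
for an equivariant homomorphism $M:H_\sad\to H'_\sad$. The same argument
for $\Phi^{-1}$ gives $\rho x=\psi'(\tau y)+M'\rho'\Phi_yx$. Hence
$(1-M'M)\rho x$ depends only on $y$, and $M'M=1$. By symmetry $MM'=1$.
\end{proof}

For an irreducible characteristic polynomial the theorem becomes a
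trichotomy. Either $\alpha$ is invertible and is classified by its
entropy, or it is expanding and is classified by its degree, or the
measure preserving transformation $\alpha$ determines the integral matrix
up to conjugacy. We can now also answer the question about operators from
which we started.

\begin{corollary}
Let $\alpha$ and $\beta$ be ergodic. A unitary $u:L^2H\to L^2H'$ with
$uL^\infty(H)u^*=L^\infty(H')$ and $us_\alpha u^*=s_\beta$ exists if and
only if \eqref{main} holds. If $\alpha$ and $\beta$ are of saddle type,
every such $u$ satisfies $uC(H)u^*=C(H')$.
\end{corollary}

\begin{proof}
The only vectors fixed by $s_\beta$ are the constants, so after
multiplying $u$ by a scalar we have $u1=1$. Conjugation by $u$ then
preserves the integral and is induced by an isomorphism $\Phi$ of measure
spaces. We get $u\phi=\phi\circ\Phi^{-1}$ for $\phi\in L^2H$, and
$us_\alpha=s_\beta u$ means that $\Phi\alpha=\beta\Phi$. Conversely every
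metric isomorphism defines such a unitary. Now apply Theorem \ref{class}
and Corollary \ref{affine}.
\end{proof}

\subsection{Examples}

\subsubsection{}\label{first}
Let $A=\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$, with
eigenvalues $2\pm\sqrt2$. It is of saddle type, and $0$ is its only fixed
point on $\Tz^2$ since $\det(A-1)=-1$. The integral matrices commuting
with $A$ form the ring $\Zz[A]\cong\Zz[\sqrt2]$. By Corollary
\ref{affine} there are no other measurable maps commuting with $A$. In
particular, the centralizer of $A$ in the group of all measure preserving
automorphisms of $\Tz^2$ is
$$\{\pm(A-1)^k:k\in\Zz\}\cong\Zz/2\times\Zz .$$

\subsubsection{}
Consider the matrices
$$B_1=\begin{pmatrix}4&10\\1&4\end{pmatrix},\qquad
B_2=\begin{pmatrix}4&5\\2&4\end{pmatrix}.$$
Both have the eigenvalues $4\pm\sqrt{10}$ and are of saddle type. We have
$B_1=PQ$ and $B_2=QP$ with
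$P=\left(\begin{smallmatrix}2&0\\0&1\end{smallmatrix}\right)$ and
$Q=\left(\begin{smallmatrix}2&5\\1&4\end{smallmatrix}\right)$. Hence the
two endomorphisms of $\Tz^2$ are factors of each other, and their natural
extensions are isomorphic even as automorphisms of compact groups. Since
$\det B_i=6$ and $\det(1-B_i)=-1$, the formulas of \cite[section 3]{CV}
give $K_0=\Zz/5\oplus\Zz$ and $K_1=\Zz$ for both C*-algebras, the class of
the unit generating $\Zz/5$. By the Kirchberg--Phillips theorem \cite{Ph},
these algebras are isomorphic.

Nevertheless the endomorphisms are not metrically isomorphic. For
$v=(a,b)\in\Zz^2$ we have
$$\det(v,B_1v)=a^2-10b^2,\qquad\det(v,B_2v)=2a^2-5b^2 .$$
The first form represents $1$, while the second represents neither $1$ nor
$-1$ modulo $5$. So $B_1$ and $B_2$ are not conjugate under $GL_2(\Zz)$.

\subsubsection{}
With $A$ as in \ref{first}, let
$A_k=\left(\begin{smallmatrix}A&k\\0&A\end{smallmatrix}\right)$,
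$k=0,1,2,\dots$, act on $\Tz^4$. The greatest common divisor of the
entries of $A_k^2-4A_k+2$ is $2k$, and it is invariant under integral
conjugacy. We obtain infinitely many exact endomorphisms of $\Tz^4$ with
the same characteristic polynomial, no two of which are metrically
isomorphic. On the other hand, the block matrices $A\oplus4$ on $\Tz^3$
and $A\oplus2\oplus2$ on $\Tz^4$ are metrically isomorphic.

\section{Rational polymorphisms}\label{poly}

Let now $H$ be any compact abelian group with countable dual. Let
$\alpha,\beta$ be commuting exact endomorphisms of $H$ with finite
kernels, which are independent in the sense that
$\Ker\alpha\cap\Ker\beta=0$. The \emph{rational polymorphism} defined by
this pair \cite[section 7]{CV} is the Haar measure of the correspondence
$$C=\{(\alpha x,\beta x):x\in H\}\subset H\times H .$$
Its Markov operator is $s=s_\alpha^*s_\beta$. It is shown in
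\cite[sections 5 and 6]{CV} that
$$s_\alpha^*s_\beta=s_\beta s_\alpha^*,\qquad L_\alpha\cap L_\beta=0 .$$
Let $C'\subset H'\times H'$ be defined in the same way by
$\alpha',\beta'$. A metric isomorphism between the two polymorphisms is an
isomorphism of measure spaces $\Phi:H\to H'$ such that $\Phi\times\Phi$
carries the Haar measure of $C$ to that of $C'$. Equivalently, the unitary
defined by $\Phi$ intertwines the two Markov operators.

\begin{theorem}
Every metric isomorphism between rational polymorphisms is affine. Two
rational polymorphisms are metrically isomorphic if and only if there is
an isomorphism of compact groups $M:H\to H'$ with $(M\times M)C=C'$.
\end{theorem}

\begin{proof}
We have $s^n=s_\beta^ns_\alpha^{*n}$. Hence
$s^{*n}s^n=s_\alpha^ns_\alpha^{*n}$ and
$s^ns^{*n}=s_\beta^ns_\beta^{*n}$ are the projections onto the functions
invariant under $\Ker\alpha^n$ and $\Ker\beta^n$, respectively. A metric
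isomorphism $\Phi$ intertwines these projections with their counterparts
on $H'$. So $(\alpha')^n\circ\Phi$ is invariant under $\Ker\alpha^n$, and
likewise for $\beta$. The function $\Delta_l(x)=\Phi(x+l)-\Phi(x)$
therefore takes values in $L_{\alpha'}$ if $l\in L_\alpha$, and in
$L_{\beta'}$ if $l\in L_\beta$. For $l\in L_\alpha$ and $m\in L_\beta$ we
find
$$\Delta_l(x+m)-\Delta_l(x)=\Delta_m(x+l)-\Delta_m(x)
\in L_{\alpha'}\cap L_{\beta'}=0 .$$
Thus $\Delta_l$ is invariant under the dense subgroup $L_\beta$ and is
constant. By Lemma \ref{fourier}, $\Phi(x)=Mx+a$. The same applies to
$\Phi^{-1}$, so $M$ is an isomorphism. Comparing supports, we get
$(M\times M)C+(a,a)=C'$. Since $C'$ is a subgroup, this implies
$(M\times M)C=C'$. The converse is clear.
\end{proof}

\end{document}
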